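\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Maxwell's equations with partial data]{Maxwell's equations with partial data: uniqueness in the domain of influence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the impedance map of the dynamical Maxwell system, measured on an arbitrary open part of the boundary during a time $T$, determines the permittivity, the permeability and the conductivity at every point within travel time $T/2$ of that part. No geometric hypothesis is made, and the region is the largest possible.
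\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary and outer unit normal $\nu$. An electromagnetic field that starts from rest and is driven from the boundary solves
\begin{equation}\label{maxwell}
\begin{gathered}
\mu\partial_t\mathcal H=-\nabla\times\mathcal E,\qquad \varepsilon\partial_t\mathcal E+\sigma\mathcal E=\nabla\times\mathcal H\qquad\text{in }(0,T)\times\Omega,\\
\mathcal E|_{t=0}=\mathcal H|_{t=0}=0,\qquad \nu\times\mathcal E|_{(0,T)\times\partial\Omega}=f.
\end{gathered}
\end{equation}
By a \emph{medium} we mean a triple $(\varepsilon,\mu,\sigma)$ of real functions in $C^\infty(\overline\Omega)$ with $\varepsilon,\mu>0$. Physical media have $\sigma\ge0$, but this sign will not be used. For a nonempty open set $\Gamma\subset\partial\Omega$, the local impedance map is
\[
\Lambda^{\Gamma,T}_{\varepsilon,\mu,\sigma}:f\mapsto\nu\times\mathcal H|_{(0,T)\times\Gamma},\qquad f\in C_c^\infty((0,T)\times\Gamma)\text{ tangential}.
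\]
We ask which part of the medium it determines.

When $\sigma=0$ the boundary control method applies; time-optimal results are in \cite{BD,De}. Kurylev, Lassas and Somersalo \cite{KLS} recover $\varepsilon$ and $\mu$ from an arbitrary $\Gamma$ once $T$ exceeds twice the time needed to fill $\Omega$ from $\Gamma$. For dissipative equations the method has required a geometric control condition \cite{KL}. With $\sigma\neq0$, Romanov \cite{Ro} recovered $\varepsilon\mu$ and $\sigma/\varepsilon$ from full data when the travel time metric $g=\varepsilon\mu\,\mathrm ds^2$ is simple. Zhai \cite{Zh} recovered all three parameters in a region foliated, starting from $\Gamma$, by surfaces that are strictly convex for $g$, provided $T$ exceeds the length of every geodesic in that region. At a fixed frequency, uniqueness is known for full data \cite{OPS}, and for local data when the inaccessible boundary lies in a plane or a sphere \cite{COS}.

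We remove the geometric hypotheses and find the exact region. Let $\dist_g$ be the distance defined by paths in $\overline\Omega$.

\begin{theorem}\label{main}
Let $\Gamma\subset\partial\Omega$ be nonempty and open, and let $T>0$. Two media satisfy
$\Lambda^{\Gamma,T}_{\varepsilon_1,\mu_1,\sigma_1}=\Lambda^{\Gamma,T}_{\varepsilon_2,\mu_2,\sigma_2}$
if and only if
\[
(\varepsilon_1,\mu_1,\sigma_1)=(\varepsilon_2,\mu_2,\sigma_2)\quad\text{on}\quad\{x\in\overline\Omega:\dist_{g_1}(x,\Gamma)\le T/2\}.
\]
In particular the whole medium is determined as soon as $T\ge2\max_x\dist_{g_1}(x,\Gamma)$.
\end{theorem}

This contains the uniqueness theorem of \cite{Zh}. There, a geodesic tangent to a leaf stays in the foliated region until both of its ends reach $\Gamma$, so that region lies within distance $T/2$ of $\Gamma$. Theorem \ref{main} also allows concave boundaries, trapped rays and arbitrarily small $\Gamma$. We know of no earlier result for $\sigma\ne0$ and finite $T$ without a geometric hypothesis, even when $\Gamma=\partial\Omega$.

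The proof uses a \emph{mixed Green kernel}, which solves the equations of the first medium in one variable and those of the second medium in the other. We continue it towards the diagonal and estimate it on shrinking spheres by raising and lowering spherical harmonics. This scheme is due to the OpenAI manuscript \cite{OAI} on the anisotropic Calder\'on problem, and it is applied to Schr\"odinger potentials in \cite{CJLT}. Those papers treat scalar elliptic equations whose Green functions agree exactly, and we use none of their results. We also draw on H\"ormander's $L^2$ method \cite{Ho65}, the Runge approximation of \cite{RS}, the use of inversions in \cite{DKSU}, and Pestov-type identities \cite{PSU}.

The new difficulty is that a finite observation time gives no exact information at any frequency $\lambda$. It gives Laplace transforms up to $O(e^{-c\lambda})$, and the conductivity makes the equations singular at $\lambda=-\sigma/\varepsilon$. We construct the mixed kernel up to errors $O(e^{-c|\lambda|^3})$, turn it into an exact but possibly divergent Laurent series in $\lambda$, and show that this series has a pole of finite order on the diagonal. Section \ref{s2} contains the elliptic tools. Sections \ref{s3} and \ref{s4} treat the boundary and the interior.

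\section{Elliptic systems with a parameter}\label{s2}

\subsection{Reduction to a Laplace system}
The Laplace transform of \eqref{maxwell} is
\begin{equation}\label{freq}
\nabla\times E=-\theta H,\qquad\nabla\times H=\gamma E,\qquad \theta=\lambda\mu,\quad\gamma=\lambda\varepsilon+\sigma .
\end{equation}
For large complex $\lambda$ put
\[
PE=E+\gamma^{-1}\nabla\times(\theta^{-1}\nabla\times E),\qquad QE=E-\nabla\big(\theta^{-1}\gamma^{-2}\nabla\cdot(\gamma E)\big).
\]
Then $PQ=QP=P+Q-1$, and $PE=0$ implies $QE=E$. The operator $L=-\theta\gamma PQ$ has the form
\begin{equation}\label{adm}
L(\lambda)=\Delta-\lambda^2n(x)+\lambda n'(x)+\sum_{j\ge0}\lambda^{-j}L^{(j)}.
\end{equation}
Here $n$ is a real scalar, $n'$ is a matrix, and the $L^{(j)}$ are first order systems whose coefficients have $C^l$ norms at most $C_l\lambda_0^j$. We call any operator of this form \emph{admissible}. The class is preserved by the transposition $L\mapsto L^t$. It is also preserved by M\"obius changes of the variable $x$, after multiplying by a positive function; components of vectors are then treated as scalars.

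Write $\|\cdot\|$ for $L^2$ norms and $\|w\|_{1,\tau}^2=\|\nabla w\|^2+\tau^2\|w\|^2$. Let $U$ be bounded and open, and let $\psi$ be a strictly convex quadratic polynomial with no critical point in $\overline U$. For $\Delta_\tau=e^{\tau\psi}\Delta e^{-\tau\psi}$ and $w\in C_c^\infty(U)$,
\begin{equation}\label{comm}
\langle[\Delta_\tau^*,\Delta_\tau]w,w\rangle=8\tau\!\int\psi''(\nabla w,\nabla\bar w)+\tau^2\psi''(\nabla\psi,\nabla\psi)|w|^2\ge c\tau\|w\|_{1,\tau}^2 .
\end{equation}
Hence, for admissible $L$, large $|\lambda|$ and $\tau\ge|\lambda|^2$,
\begin{equation}\label{carl}
\|e^{\tau\psi}w\|\le C\|e^{\tau\psi}L(\lambda)w\|,\qquad w\in H_0^2(U).
\end{equation}

\begin{lemma}\label{inverse}
There are $\lambda_1,\tau_0,C$, depending only on $U$, $\psi$ and the bounds in \eqref{adm}, with the following property. For $\tau\ge\tau_0$ there is a family $S_\tau(\lambda):H^{-1}(U)\to L^2(U)$, holomorphic in $|\lambda|>\lambda_1$, such that $LS_\tau=I$ and
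\[
\|e^{-\tau\psi}S_\tau(\lambda)f\|\le Ce^{C|\lambda|}\|e^{-\tau\psi}f\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
Let $\alpha_0$ be large, $\delta$ small and $\tau\ge\alpha_0^2/\delta^2$. For $k\in\mathbb Z$ put $\tau_k=\tau+k_+$, and define $b_k$ by $b_0=1$ and $b_k/b_{k-1}=\alpha_0+\delta k_+$. We look for $S_\tau f=\sum_k b_k^{-1}e^{\tau_k\psi}v_k\lambda^k$. Comparing powers of $\lambda$ gives a system $\mathbb Lv=(\delta_{k0}e^{-\tau\psi}f)_k$ whose adjoint is $\mathbb L^*=\mathbb A+\mathbb V+\mathbb W$, with
\[
(\mathbb Aw)_k=\Delta_{\tau_k}w_k,\qquad(\mathbb Vw)_k=V_kw_{k+2},\qquad V_k=-n\frac{b_{k+2}}{b_k}e^{(\tau_k-\tau_{k+2})\psi}.
\]
The term $\lambda^{-j}L^{(j)}$ enters $\mathbb W$ with a factor $(C\lambda_0/\alpha_0)^j$, and $\lambda n'$ with a factor $O(\tau_k)$. So $\|\mathbb Ww\|^2\le C\sum\|w_k\|^2_{1,\tau_k}$. Moreover $\|V_k\|_{C^2}\le C\delta^2\tau_k^2$, $|V_{k+2}-V_k|\le C\delta^2\tau_k$ and $|\tau_{k+2}-\tau_k|\le2$. Therefore $[\mathbb A^*,\mathbb V]$ and $[\mathbb V^*,\mathbb V]$ are bounded as quadratic forms by $C\delta^2\sum\tau_k\|w_k\|_{1,\tau_k}^2$. By \eqref{comm},
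\[
\sum\tau_k\|w_k\|^2_{1,\tau_k}\le C\|\mathbb L^*w\|^2
\]
for finite sequences of test functions. The Riesz theorem gives a solution $v$, linear in $f$, with $\sum\|v_k\|^2\le C\|e^{-\tau\psi}f\|^2_{H^{-1}}$. Since $b_k=\alpha_0^k$ for $k\le0$ and $b_k\ge\delta^kk!$ for $k\ge0$, the lemma follows with $\lambda_1=2\alpha_0$.
\end{proof}

Let $S=S_{\tau_0}$, and let $S':L^2\to H_0^1$ be the transpose of the corresponding right inverse of $L^t$. Then $\mathcal G=S+S'-SLS'$ satisfies $L\mathcal G=I$, and $\mathcal GLu=u$ for $u\in C_c^\infty(U)$. Write $\mathcal Gf(y)=\int\mathcal G(\lambda;x,y)f(x)\,\mathrm dx$. Off the diagonal this kernel is annihilated by $L_x^t$ and by $L_y$. Interior elliptic estimates give, on compact subsets of $U\times U$,
\begin{equation}\label{green}
|\partial^\alpha\mathcal G(\lambda;x,y)|\le C'_\alpha e^{C_0|\lambda|}|x-y|^{-N_\alpha},\qquad|\lambda|>\lambda_1,
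\end{equation}
with $C_0$ independent of $\alpha$ and of the compact set.

\subsection{Asymptotic solutions}
Let $A$ and $B$ be admissible operators in $x$ and in $y$. They act on the rows and on the columns, respectively, of matrix functions of $X=(x,y)\in\R^6$, so they commute.

\begin{definition}
A family $G(\lambda)$ of functions on an open set $O\subset\R^6$ is \emph{moderate}, respectively \emph{negligible}, if on each compact set its $L^2$ norm is at most $e^{C|\lambda|^2}$, respectively $e^{-c|\lambda|^3}$, for large $|\lambda|$. The constants $C,c>0$ may depend on the set. An \emph{asymptotic solution} is a moderate $G$ such that $AG$ and $BG$ are negligible. It is \emph{almost holomorphic} if for each $O'\Subset O$ there is $c>0$ such that, for all large $M\in2^{\mathbb N}$, it is within $e^{-cM^3}$ in $H^1(O')$ of a function $G^M$ holomorphic in $M/2<|\lambda|<4M$.
\end{definition}

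Since $A+B$ is elliptic, an asymptotic solution is moderate in $H^2_{\rm loc}$, and is negligible in $H^2_{\rm loc}$ if it is negligible. We identify asymptotic solutions whose difference is negligible. They can be glued by partitions of unity, and so form a sheaf. Mollifying at scale $e^{-c'|\lambda|^3}$ with $c'$ small, we may assume that $AG$ and $BG$ are negligible in $H^1$ on any given relatively compact set.

\begin{lemma}\label{ucp}
If $O$ is connected and an asymptotic solution is negligible, or almost holomorphic, on a nonempty open subset, then it is so on $O$.
\end{lemma}

\begin{proof}
It suffices to pass from a ball $\{|X-X_0|<r\}\Subset O$ to a neighborhood of a boundary point $X_1$. Put $\psi=e^{-K|X-X_0|^2}-e^{-Kr^2}-\delta|X-X_1|^2$, with $K$ large and $\delta$ small. The classical Carleman estimate $\tau^{1/2}\|e^{\tau\psi}w\|_{1,\tau}\le C\|e^{\tau\psi}\Delta w\|$ holds for $w$ supported near $X_1$. It gives a left inverse of $\Delta$ with the same weighted bound. For $\tau=c'M^3$, a Neumann series turns it into a left inverse $S(\lambda)$ of $A+B$, holomorphic in $M/2<|\lambda|<4M$. For a cutoff $\chi$ equal to $1$ near $X_1$,
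\[
\chi G=S(\lambda)\big(\chi(A+B)G+[A+B,\chi]G\big).
\]
Split the commutator term into a part supported in $\{\psi\le-2a\}$, for some $a>0$, and a part compactly supported in the ball. In the second part replace $G$ by $0$, or by $G^M$. If $c'$ is small, all that is discarded contributes $O(e^{-a\tau/2})$ in $H^1$ on $\{\psi>-a\}$.
\end{proof}

Put $\kappa_k=1+|k|$, $\beta_k=(k!)^{2/5}$ for $k\ge0$, and $\beta_k=(|k|!)^{-2/5}$ for $k<0$. Let $\mathscr H_s$ be the Hilbert space of formal series $\sum_{k\in\mathbb Z}G_k\lambda^k$ with norm $(\sum\beta_k^2e^{2s\kappa_k}|G_k|^2)^{1/2}$. We have
\begin{equation}\label{shift}
\beta_k/\beta_{k-1}\le C\kappa_k^{2/5},\qquad\beta_k/\beta_{k+j}\le(\lfloor j/2\rfloor!)^{-2/5}\quad(j\ge0).
\end{equation}
So convergent power series in $\lambda^{-1}$ act boundedly on $\mathscr H_s$, and multiplication by $\lambda$ or $\lambda^2$ costs at most a factor $C\kappa_k$. These bounds are locally uniform in $s$.

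\begin{lemma}\label{series}
An almost holomorphic asymptotic solution $G$ determines a series $\sum G_k\lambda^k$, lying in $C^\infty(O;\mathscr H_s)$ for every $s$, that is annihilated exactly by $A$ and $B$. Where $G$ is holomorphic in $|\lambda|>\lambda_1$, this is its Laurent series.
\end{lemma}

\begin{proof}
The Laurent coefficients of $G^M$ satisfy, in $H^1(O')$,
\[
\|G_k^M\|\le e^{CM^2}M^{-k},\qquad\|G_k^M-G_k^{2M}\|\le2e^{-cM^3}(2M)^{-k}.
\]
Hence $G_k=\lim_MG_k^M$ exists and does not depend on the choices. Taking $M\approx\sqrt k$ gives $\|G_k\|\le C^kk^{-k/2}$ for $k>0$. Summing from a fixed $M$ gives $\|G_k\|\le C^{|k|}|k|^{|k|/3}$ for $k<0$. As $1/3<2/5<1/2$, the series lies in every $\mathscr H_s$.

Each Laurent coefficient of $AG^M$ and $BG^M$ tends to zero in $H^{-1}$, and $\sum_{j\ge-2}\lambda_0^j\|G^M_{k+j}-G_{k+j}\|\to0$. So the equations hold. Smoothness follows from elliptic regularity and \eqref{shift}.
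\end{proof}

\subsection{Extension across pseudoconvex surfaces}
\begin{definition}
A real function $\phi$ is \emph{strictly pseudoconvex} at a point if $\nabla_x\phi\ne0$, $\nabla_y\phi\ne0$, and $\phi''(V,\bar V)>0$ whenever
\[
V=\Big(\frac{\zeta}{|\nabla_x\phi|^2},-\frac{\zeta'}{|\nabla_y\phi|^2}\Big),\quad\zeta\cdot\zeta=\zeta'\cdot\zeta'=0,\quad\Re\zeta=\nabla_x\phi,\quad\Re\zeta'=\nabla_y\phi.
\]
\end{definition}
Since $\mathrm d\phi(V)=0$, this depends only on the oriented level surface.

\begin{proposition}\label{hartogs}
Suppose $\phi(0)=0$ and $\phi$ is strictly pseudoconvex at $0$. Every asymptotic solution $G$ defined in $\{\phi>0\}$ near $0$ extends to a neighborhood of $0$.
\end{proposition}

\begin{proof}
\emph{The weight.} Replacing $\phi$ by $\phi+K\phi^2$, we may assume that $\phi''(0)$ is positive on all nonzero vectors $(c_1\zeta,c_2\zeta')$, $c_j\in\mathbb C$. Call this the Levi condition. For small $\delta_0$ it also holds for $\phi-2\delta_0|X|^2$; let $\phi_1$ and $\phi_2$ be the linear and quadratic Taylor terms of this function. Put
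\[
\Psi=\phi_1+\chi(X/\delta)\phi_2+\delta^2F(|X|^2/\delta^2).
\]
Here $\chi=1$ on $|X|\le1$ and $\supp\chi\subset\{|X|<2\}$, while $F$ is convex, vanishes near $0$, and has $F'=K$ on $[1,\infty)$. We have $\Psi''\ge\phi_2''$ for $|X|\le\delta$. For large $K$, independent of $\delta$, we have $\Psi''>0$ for $|X|\ge\delta$. Also $\nabla\Psi=\nabla\phi(0)+O(\delta)$ for $|X|\le4\delta$. So for small $\delta$ the Levi condition holds for $\Psi$ on $|X|\le4\delta$. Moreover $\Psi=K|X-X_1|^2+\text{const}$ for $|X|\ge2\delta$, and $\Psi\le\phi-\delta_0|X|^2$ near $0$.

\emph{The estimate.} Cut off the lower order terms of $A$ in $x$ and of $B$ in $y$, so that both are defined on $\R^6$. Let $A_\tau=e^{\tau\Psi}Ae^{-\tau\Psi}$, and define $B_\tau$ likewise. We claim that for $\tau\ge C|\lambda|^2$ and test functions $f=(f_1,f_2)$ and $w$,
\begin{gather}
\|f\|^2\le\mathcal Q(f):=\|B_\tau f_1-A_\tau f_2\|^2+\|A_\tau^*f_1+B_\tau^*f_2\|^2,\label{h1}\\
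\|w\|^2\le\|A_\tau w\|^2+\|B_\tau w\|^2.\label{h0}
\end{gather}
Expanding the squares gives
\begin{multline*}
\mathcal Q(f)=\|A_\tau^*f\|^2+\|B_\tau^*f\|^2+\langle[B_\tau^*,B_\tau]f_1,f_1\rangle\\
+\langle[A_\tau^*,A_\tau]f_2,f_2\rangle-2\Re\langle[A_\tau^*,B_\tau]f_1,f_2\rangle .
\end{multline*}
Take first $A=\Delta_x$ and $B=\Delta_y$. The commutator terms have principal symbol $8\tau\Psi''(V,\bar V)$, where $V=(f_2\zeta,-f_1\zeta')$ and $(\zeta,\zeta')=\tau\nabla\Psi-i\xi$. For $|X|\le4\delta$ this is positive definite in $f$ on the common characteristic set of $A_\tau^*$ and $B_\tau^*$. G\aa rding's inequality with a parameter gives
\begin{equation}\label{inner}
\tau\|f\|_{1,\tau}^2\le C\mathcal Q(f),\qquad\supp f\subset\{|X|<4\delta\}.
\end{equation}
This estimate absorbs the lower order terms of $A$ and $B$.

If $\supp f\subset\{|X|>2\delta\}$, the variables separate and $\mathcal Q(f)\ge\|B_\tau f_1\|^2+\|A_\tau f_2\|^2$. Put $\mathfrak a=\nabla_x-\tau\nabla_x\Psi$. The relations $[\mathfrak a_i^*,\mathfrak a_j]=4K\tau\delta_{ij}$ give $\|\mathfrak a\cdot\mathfrak aw\|^2\ge8K\tau\|\mathfrak aw\|^2\ge96K^2\tau^2\|w\|^2$. This again absorbs the lower order terms, and the same holds in $y$. Thus
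\begin{equation}\label{outer}
\tau^2\|f\|^2\le C\mathcal Q(f),\qquad\supp f\subset\{|X|>2\delta\}.
\end{equation}
For general $f$, ellipticity bounds $\|\nabla f\|^2$ on $\{|X|<4\delta\}$ by $C(\tau^2\|f\|^2+\mathcal Q(f))$. Apply \eqref{inner} and \eqref{outer} with cutoffs equal to $1$ on $|X|\le3\delta$ and on $|X|\ge3\delta$. We obtain
\[
\tau\|f\|^2_{1,\tau;|X|<3\delta}\le C(\mathcal Q(f)+\tau^2\|f\|^2),\qquad\tau^2\|f\|^2\le C(\mathcal Q(f)+\|f\|^2_{1,\tau;|X|<3\delta}),
\]
and \eqref{h1} follows. The proof of \eqref{h0} is the same and uses only the diagonal commutators.

Estimate \eqref{h1} extends to all $f\in L^2$ with $\mathcal Q(f)<\infty$. Indeed the coefficients of $\nabla\Psi$ grow linearly, so by elliptic estimates the commutators with $\chi(X/R)$ applied to $f$ tend to zero as $R\to\infty$.

\emph{The extension.} Put $dw=(Aw,Bw)$ and $d(f_1,f_2)=Bf_1-Af_2$, so that $d^2=0$. Write $\|\cdot\|_\tau=\|e^{\tau\Psi}\cdot\|$. Let $r$ be small and $a=\delta_0r^2/16$. Choose $\chi_0$ equal to $0$ for $\phi\le a$ and to $1$ for $\phi\ge2a$. Choose $\chi_1$ supported in $|X|<r$ and equal to $1$ on $|X|\le r/2$. Set $v=\chi_1[d,\chi_0]G$. Then
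\[
dv=[d,\chi_1][d,\chi_0]G-\chi_1[d,\chi_0]dG.
\]
The first term is moderate and supported in $\{\Psi\le-2a\}$, and the second is negligible. Thus $\|dv\|_\tau\le e^{C|\lambda|^2-2a\tau}$ for $\tau'\le\tau\le\tau''$, where $\tau'=C|\lambda|^2$ and $\tau''=c'|\lambda|^3$ with $c'$ small.

Let $w_\tau$ minimize $\|v-dw\|_\tau$ over the completion of $C_c^\infty$ in the norm $\|dw\|_\tau$. By \eqref{h1} applied to $e^{\tau\Psi}(v-dw_\tau)$, we have $\|v-dw_\tau\|_\tau\le\|dv\|_\tau$. Since $\Psi$ is bounded below, \eqref{h0} gives
\[
\|w_\tau-w_{\tau+1}\|_\tau\le e^{C|\lambda|^2-2a\tau},\qquad\|w_\tau\|_\tau\le\|v\|_\tau\le e^{C|\lambda|^2+2a\tau}.
\]
Summing in unit steps from $\tau'$ shows that $w_{\tau''}$ is moderate on $\{\Psi>-a\}$. So $\chi_0G-w_{\tau''}$ is an asymptotic solution on $\{|X|<r/2,\ \Psi>-a\}$. It differs negligibly from $G$ where $\Psi>3a$. As $a=O(r^2)$, that set is reached from $0$ along $\nabla\phi(0)$. By Lemma \ref{ucp} the two agree in $\{\phi>0\}$ near $0$.
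\end{proof}

\begin{lemma}\label{sweep}
Let $S$ be relatively closed in $O$, and let $\phi\in C^\infty(O)$. Suppose that for each $s>s_0$:
\begin{enumerate}
\item $S\cap\{\phi\ge s\}$ is compact, and $\phi$ is strictly pseudoconvex at its points;
\item no component of $\{\phi>s\}\setminus S$ is relatively compact in $O$.
\end{enumerate}
Then every asymptotic solution $G$ on $O\setminus S$ extends to $(O\setminus S)\cup\{\phi>s_0\}$.
\end{lemma}

\begin{proof}
A component of $\{\phi>s\}$ contained in $S$ would contain a critical point of $\phi$. So extensions are unique, and there is a least $s\ge s_0$ such that $G$ extends to $(O\setminus S)\cup\{\phi>s\}$. Suppose $s>s_0$.

Proposition \ref{hartogs} extends $G|_{\{\phi>s\}}$ across each point of $S\cap\{\phi=s\}$, and the germs are unique by Lemma \ref{ucp}. Hence there is an asymptotic solution $\tilde G$ near $\{\phi\ge s\}$ that equals $G$ near $\{\phi\ge s\}\setminus S$. Let $\mathcal K$ be a compact neighborhood of $S\cap\{\phi\ge(s+s_0)/2\}$. For $s'<s$ close to $s$, using $\tilde G$ in $\mathcal K$ and $G$ outside defines an asymptotic solution on $\{\phi>s'\}$. By (2) and Lemma \ref{ucp} it equals $G$ off $S$. This contradicts the choice of $s$.
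\end{proof}

\section{Boundary determination}\label{s3}

The following is \cite[Theorem 2]{Zh}. We give a short proof in the generality needed here.

\begin{theorem}\label{jets}
If two media have the same map $\Lambda^{\Gamma,T}$, their difference vanishes to infinite order on $\Gamma$.
\end{theorem}

\begin{proof}
Let $\lambda\to+\infty$, and let $(E_j,H_j)$ solve \eqref{freq} for medium $j$, with $\nu\times E_j=f$ supported in $\Gamma$. Take the input $\vartheta(t)f(x)$ in \eqref{maxwell}, with $0\le\vartheta\in C_c^\infty(0,T/2)$, and apply the Laplace transform. Energy estimates show that $\nu\times(H_1-H_2)=O(e^{-\lambda T/3}\|f\|_{H^2})$ in $H^{-1/2}(\Gamma)$. Green's formula then gives
\begin{equation}\label{aless}
\int_\Omega(\gamma_1-\gamma_2)E_1\cdot\bar E_2-(\theta_1-\theta_2)H_1\cdot\bar H_2=O(e^{-\lambda T/3}\|f\|_{H^2}^2).
\end{equation}

In boundary normal coordinates take $f=\chi(x')e^{i\lambda\xi\cdot x'}\nu\times\mathbf e$, where $\xi\ne0$ and $\mathbf e(x')$ is a unit tangent vector orthogonal to $\xi$. Put $k_j=(|\xi|^2+\varepsilon_j\mu_j)^{1/2}$ on $\Gamma$. The solution has the usual boundary layer expansion in powers of $\lambda^{-1}$. Each term is $e^{\lambda(i\xi\cdot x'-k_jx_3)}$ times a polynomial in $\lambda x_3$, found from the constant coefficient problem in a half space. The remainders are controlled by the coercivity of $\gamma P$. The leading amplitudes of $E_j$ and $H_j$ are $\chi\mathbf e$ and $-\mu_j^{-1}\chi(i\xi+k_j\nu)\times\mathbf e$. So $k_1/\mu_1=k_2/\mu_2$ for all $\xi$, which gives $\varepsilon_1=\varepsilon_2$ and $\mu_1=\mu_2$ on $\Gamma$.

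Suppose now that, for some $m\ge1$, the differences of $\varepsilon,\mu,\sigma$ are $\dot\varepsilon x_3^m$, $\dot\mu x_3^m$, $\dot\sigma x_3^{m-1}$ up to higher order. The coefficient of $\lambda^{-m}$ in \eqref{aless} gives, since $\chi$ is arbitrary,
\[
\dot\varepsilon+\frac{2k}m\dot\sigma-\frac{2k^2-\varepsilon\mu}{\mu^2}\dot\mu=0\qquad\text{for all }k>\sqrt{\varepsilon\mu}.
\]
Hence $\dot\varepsilon=\dot\mu=\dot\sigma=0$, and induction on $m$ finishes the proof.
\end{proof}

\section{Interior determination}\label{s4}

We shall also drive the field by a current $J$. This means that $-J$ is added to the right side of the second equation in \eqref{maxwell}, and $f=0$. The main step is the following local statement.

\begin{theorem}\label{local}
Let two media on a bounded smooth domain $\widetilde\Omega$ coincide in a ball $W\Subset\widetilde\Omega$. Suppose that, for some $\delta>0$, every current in $C_c^\infty((0,\infty)\times W)$ produces the same electric field in $(0,2\delta)\times W$ for both media. Then the media coincide in a neighborhood of $\overline W$.
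\end{theorem}

\subsection{Reduction to the local statement}
\begin{lemma}\label{tataru}
Let $V$ be open and connected. Let $u=(\mathcal E,\mathcal H)$ be a smooth solution of the homogeneous Maxwell equations in $\R\times V$ that vanishes for $t<0$. If $u=0$ in $(-\infty,T)\times W_0$, with $W_0\subset V$ open, then $u(t,x)=0$ for $t<T-\dist_g(x,W_0)$, the distance being taken within $V$.
\end{lemma}

\begin{proof}
Put $\Box=\varepsilon\mu\partial_t^2-\Delta$. Since $\nabla\cdot(\mu\mathcal H)=0$ and
\[
\mu\partial_t^2\mathcal H+\nabla\times(\varepsilon^{-1}\nabla\times\mathcal H)=\nabla(\sigma/\varepsilon)\times\mathcal E-(\sigma\mu/\varepsilon)\partial_t\mathcal H,
\]
both $\Box\mathcal H$ and $\partial_t\mathcal E$ are combinations of $\mathcal E,\mathcal H,\nabla_{t,x}\mathcal H$ with coefficients independent of $t$.

Suppose $u=0$ for $t<\varphi(x)$ near $X_0=(\varphi(x_0),x_0)$, where $|\mathrm d\varphi(x_0)|_g>1$. We use Tataru's two results for this noncharacteristic surface \cite{Ta95,Ta99}; see also \cite{LL}.
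\begin{itemize}
\item There is a quadratic polynomial $\psi$, with $\psi(X_0)=0$, $\partial_t\psi(X_0)=-1$, and $\psi<0$ at the other points of $\{t\ge\varphi\}$ near $X_0$, and there are $\kappa,d>0$, such that $\mathcal Q=e^{\kappa\partial_t^2/2\tau}e^{\tau\psi}$ satisfies
\[
\tau\|\mathcal Qw\|_{1,\tau}^2\le C\|\mathcal Q\Box w\|^2+Ce^{-d\tau}\big(\|e^{\tau\psi}\Box w\|^2+\|e^{\tau\psi}w\|_{1,\tau}^2\big)
\]
for large $\tau$ and $w$ supported near $X_0$.
\item If $w$ has compact support and $\|\mathcal Qw\|=O(e^{-d'\tau})$, then $w=0$ where $\psi>-d'$.
\end{itemize}
We also have $\mathcal Q\partial_t=((1-\kappa\psi_{tt})\partial_t-\tau\psi_t)\mathcal Q$. Pair this identity, applied to $w$, with $\mathcal Qw$, take real parts, and bound the Gaussian tails. After decreasing $d$, this gives
\[
\tau\|\mathcal Qw\|\le C\|\mathcal Q\partial_tw\|+Ce^{-d\tau}\|e^{\tau\psi}w\|.
\]
Apply the two estimates to $\chi\mathcal H$ and $\chi\mathcal E$, with $\chi$ a cutoff near $X_0$, and add. The coupling terms are absorbed, because their coefficients commute with $\mathcal Q$. So $\|\mathcal Q\chi u\|$ decays exponentially, and $u=0$ near $X_0$.

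Let $t_*(x)$ be the smaller of $T$ and $\inf\{t:(t,x)\in\supp u\}$. This function is bounded and lower semicontinuous. We have shown that a smooth function touching it from below, at a point where $t_*<T$, has $g$-gradient of length at most $1$. On a small geodesic ball of radius $r$ about $x_1$, the function $t_*+s+\delta s/(r-s)$, with $s=\dist_g(\cdot,x_1)$, must therefore have its minimum at $x_1$. Letting $\delta\to0$, we see that $t_*$ is locally $1$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{local}]
Suppose the maps agree, and let $x_*\in\Omega$ satisfy $\dist_{g_1}(x_*,\Gamma)<T/2$. Enlarge $\Omega$ to a smooth domain $\widetilde\Omega$ by pushing out a small compact part of $\Gamma$. By Theorem \ref{jets}, both media extend smoothly by the same coefficients. We can arrange that a path $x(s)$, $0\le s\le1$, in $\widetilde\Omega$ runs from the added part to $x_*$ and has $g_1$-length less than $T/2-2\delta$, for some $\delta>0$.

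Let $W_s\Subset\widetilde\Omega$ be the ball of a small fixed radius about $x(s)$, with $W_0$ in the added part. Put $V_s=\bigcup_{s'\le s}W_{s'}$. Each point of $V_s$ is joined to $W_0$ within $V_s$ by a path of length less than $T/2-\delta$.

Let $u_j$ be the field in $\widetilde\Omega$ produced in medium $j$ by a current in $W_0$. The tangential trace of $\mathcal E_1$ on $\partial\Omega$ is supported in $\Gamma$. Replace $u_1$ inside $\Omega$ by the solution for medium $2$ with that trace. For $t<T$ the tangential traces of both fields match across $\Gamma$, so the result is $u_2$. Thus $u_1=u_2$ in $W_0$ for $t<T$.

Assume the media agree on $V_s$. By Lemma \ref{tataru}, $u_1=u_2$ in $V_s$ for $t<T/2+\delta$. The expression $\iint\mathcal E^J(t-t',x)\cdot J'(t',x)\,\mathrm dt'\mathrm dx$ is symmetric in the currents $J,J'$, because $\gamma P$ is symmetric. Hence currents in $V_s$ produce equal fields in $W_0$ for $t<T/2+\delta$. By Lemma \ref{tataru} again, they produce equal fields in $V_s$ for $t<2\delta$. Theorem \ref{local} now shows that the media agree near $\overline{W_s}$. The set of $s$ for which they agree on $V_s$ is therefore open. It is also closed and contains $0$, so they agree at $x_*$. Continuity gives agreement on the closed region.

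Conversely, suppose the media agree on that region. At every other point both distances to $\Gamma$ are at least $T/2$. By finite speed of propagation, the difference of the two solutions of \eqref{maxwell} solves the system of medium $1$ with zero boundary data and a source supported where $t\ge T/2$ and $\dist_{g_1}(x,\Gamma)\ge T/2$. So it vanishes on $\Gamma$ for $t<T$.
\end{proof}

The rest of the paper proves Theorem \ref{local}. Subscripts $1,2$ on $P,Q,L$ refer to the two media. We take $A=L_1^t$ acting in $x$ and $B=L_2$ acting in $y$.

\subsection{Construction of the mixed kernel}
Fix a point of $\partial W$ as the origin. Replace $W$ by a smaller ball of radius $\ell$, tangent to it there, and take $\ell$ as the unit of length and time. Now $W$ is a unit ball, $\widetilde\Omega$ contains $\{|x|\le10\}$, and the coefficients are bounded with all derivatives uniformly in $\ell$. In this subsection, constants without a prime are independent of $\ell$.

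For large real $\lambda$, let $R_j=P_j^{-1}$ on $\widetilde\Omega$, with $\nu\times E=0$ on the boundary. By coercivity $\|R_j\|_{L^2\to L^2}\le C$. Laplace transformation with currents $\vartheta(t)f(x)$, where $0\le\vartheta\in C_c^\infty(0,\delta/\ell)$, gives
\begin{equation}\label{data}
\|(R_1-R_2)f\|_{L^2(W)}\le C'e^{-T_*\lambda}\|f\|,\qquad f\in L^2(W),\quad T_*=\frac{\delta}{2\ell}.
\end{equation}

Let $\mathcal G$ be the local inverse of $L_1$ on $\{|x|<10\}$ from Section \ref{s2}, and put $G^0=Q_{1,y}\mathcal G$. Off the diagonal, $AG^0=0$ and $P_{1,y}G^0=0$, and $G^0$ satisfies bounds of the form \eqref{green}.

Near $0$ we also use fixed M\"obius coordinates in which $W$ is the complement of
\[
\B=\{|y-e_3|\le1\}=\{|y|^2\le2y_3\}.
\]
In these coordinates put $\psi=-y_3+|y|^2/4$, so that $\psi\le-y_3/2\le0$ on $\B$. Let $\Omega_0$ be the interior of $\B\cap\{y_3\le3b\}$, with $b$ so small that $|y|<1/8$ on $\Omega_0$ in the original coordinates.

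\begin{proposition}\label{transfer}
For small $\ell$ there are a ball $U$ about $0$ and bounded linear operators $\mathcal W(\lambda):H^1(\Omega_0)\to H_0^2(\Omega_0)$ with the following property. Let $\varphi(\lambda)\in H^2(\{|y|<5\})$ be holomorphic in $|\lambda|>\lambda_1$, with norm at most $C'e^{C_0|\lambda|}$, and let $P_1\varphi$ be supported in a compact set $\mathcal K\subset W$. Then on $U$ the family $\mathcal W\varphi$ is moderate and $L_2(\varphi+\mathcal W\varphi)-L_1\varphi$ is negligible. The bounds depend on $\varphi$ only through $C'$ and $\mathcal K$.
\end{proposition}

\begin{proof}
Let $\chi(y_3)$ equal $1$ for $y_3\le b$ and $0$ for $y_3\ge2b$. Put $F=\chi(L_1-L_2)\varphi$, which is supported in $\overline{\Omega_0}$; note that $L_1-L_2$ has order one. Throughout, powers of $\lambda$ are absorbed in $e^{C_1|\lambda|}$, where $C_1$ may increase from line to line.

\emph{Step 1: approximation for real $\lambda$.} Put $f=P_1\varphi$ and $\varphi_0=\varphi-R_1f$, so that $P_1\varphi_0=0$. Let $W'$ be the ball of radius $1/4$ concentric with $W$. For $q\in L^2(\{|y|<1/4\})$, the field $v=R_1(\gamma_1^{-1}q)$ solves $L_1v=0$ for $1/4<|y|<5$.

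With a new variable $y_4$, the function $e^{i\lambda y_4}v$ solves an elliptic system with principal part $\Delta+\varepsilon_1\mu_1\partial_4^2$ and uniformly bounded lower order terms. The three ball inequality for this system gives
\[
\|v\|_{L^2(1/3<|y|<1/2)}\le C\big(e^{Cs}\|v\|_{L^2(W')}+e^{-s}\|q\|\big),\qquad s\ge0.
\]
For a cutoff $\chi_1$ that drops from $1$ to $0$ in this shell, $\int\varphi_0\cdot q=\int\gamma_1P_1(\chi_1\varphi_0)\cdot v$. By the Hahn--Banach theorem there is $f'\in L^2(W')$ with
\[
\|f'\|\le C'e^{C_1\lambda+Cs},\qquad\|\varphi_0-R_1f'\|_{L^2(|y|<1/4)}\le C'e^{C_1\lambda-s}.
\]
Put $\varphi_j=R_j(f+f')$ and $u=\varphi_2-\varphi_1$. The media agree on $W$, so $L_2\varphi_2=L_1\varphi_1$, that is, $L_2u=(L_1-L_2)\varphi_1$. Elliptic estimates bound $u$ in $H^3(W)$ by $C'e^{C_1\lambda+Cs}$. Interpolating with \eqref{data}, we get
\[
\|u\|_{H^2(W)}\le C'e^{C_1\lambda+Cs-T_*\lambda/3},\qquad\|\varphi-\varphi_1\|_{H^1(\Omega_0)}\le C'e^{C_1\lambda-s}.
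\]
Subtract from $u$ a bounded $H^2$ extension of $u|_W$, and multiply by $\chi$. This gives $w\in H_0^2(\Omega_0)$ with
\begin{equation}\label{real}
\|e^{\tau\psi}(F-L_2w)\|\le C'e^{C_1\lambda}\big(e^{-s}+e^{Cs}(e^{-T_*\lambda/3}+e^{-b\tau/2})\big),\qquad\tau\ge0 .
\end{equation}

\emph{Step 2: passage to complex $\lambda$.} Let $|\lambda_*|$ be large and $|\lambda_*|^2\le\tau\le|\lambda_*|^3$. Let $v_*$ solve $L_2^t(\lambda_*)v_*=0$ in $\Omega_0$, with $\|e^{-\tau\psi}v_*\|=1$. Take $S_\tau$ from Lemma \ref{inverse} for $L_2^t$, and put
\[
v(\lambda)=v_*-S_\tau(\lambda)\big(L_2^t(\lambda)-L_2^t(\lambda_*)\big)v_*,\qquad\Theta(\lambda)=\int_{\Omega_0}F(\lambda)\cdot v(\lambda).
\]
Then $L_2^t(\lambda)v(\lambda)=0$, $v(\lambda_*)=v_*$, and $\|e^{-\tau\psi}v(\lambda)\|\le C\tau e^{C_1|\lambda|}$.

Let $R=\tau/T_*$. The function $\Theta$ is holomorphic in $\lambda_1<|\lambda|<4R$ and bounded there by $C'\tau e^{4C_1R}$. On the segment $[R,4R]$, estimate \eqref{real} with $s$ a small multiple of $\tau$ improves this bound by a factor $e^{-c_1\tau}$.

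The harmonic measure of the segment in the slit annulus is at least an absolute constant $c_2$ on $|\lambda|=2R$. At $\lambda_*$ it is therefore at least
\[
c_2\frac{\log(|\lambda_*|/\lambda_1)}{\log(2R/\lambda_1)}\ge\frac{c_2}4 .
\]
Fix $\ell$ so small that $4C_1/T_*<c_1c_2/8$. The two constants theorem gives $|\Theta(\lambda_*)|\le C'e^{-2a\tau}$ with a fixed $a>0$.

\emph{Step 3: the operators.} By \eqref{carl}, a unique $w_\tau\in H_0^2(\Omega_0)$ minimizes $\|e^{\tau\psi}(F-L_2w)\|$, and it depends linearly on $F$. The residual $r_\tau=F-L_2w_\tau$ satisfies $L_2^t(e^{2\tau\psi}\bar r_\tau)=0$. Step 2, with $v_*$ a multiple of $e^{2\tau\psi}\bar r_\tau$, shows that
\[
\|e^{\tau\psi}r_\tau\|\le C'e^{-2a\tau},\qquad|\lambda|^2\le\tau\le|\lambda|^3 .
\]
By \eqref{carl}, the same bound holds for $\|e^{\tau\psi}(w_\tau-w_{\tau+1})\|$. Summing from $\tau=|\lambda|^2$, we see that $\mathcal W\varphi:=w_{|\lambda|^3}$ is moderate on $\{\psi>-a\}$, and its residual is negligible there. Take $U\subset\{\psi>-a,\ y_3<b\}$.
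\end{proof}

For $x\in W$, apply Proposition \ref{transfer} to the columns of $G^0(x,\cdot)$, cut off near $y=x$. Define
\[
G=G^0+\mathcal W\big(G^0(x,\cdot)\big)\quad\text{for }x\in W,\qquad G=G^0\quad\text{for }y\in W.
\]
The two definitions are consistent, because functions in the range of $\mathcal W$ vanish on $W$. By linearity $AG=0$. Hence $G$ is an asymptotic solution on $U\times U$ minus $\B\times\B$ and the diagonal.

\subsection{Continuation of the kernel}
We apply Lemma \ref{sweep} three times. Decrease $b$ so that $\B\cap\{y_3\le3b\}\Subset U$.

\emph{First step.} Let $O\subset U\times U$ be defined by $x_3<b/4$ and $b/2<y_3<3b$. Take $S=O\cap(\B\times\B)$, $s_0=0$, and
\[
\phi=K'\psi(x)+e^{K\psi_0(y)}-1,\qquad\psi_0=e^{y_1}(y_3-b/2)(3b-y_3).
\]
The function $\psi$ is convex, and $\nabla\psi_0\ne0$ on the closed slab. So $\phi$ is strictly pseudoconvex when $K$ is large. For $K'$ large, $S\cap\{\phi\ge s\}$ is compact, since $\psi\le-x_3/2$ on $\B$. Moving $x$ in the direction $-e_3$ increases $\phi$ and does not enter $S$, which gives condition (2).

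Thus, for some $c_0>0$, $G$ extends to the points of $\B\times\B$ with $x_3\le c_0$ and $b\le y_3\le2b$. The same holds with $x$ and $y$ exchanged.

\emph{Second step.} Fix $0<\delta<1$, and let $\eta>0$ be small. Let $O\subset U\times U$ be defined by $x\ne y$ and $-\eta<x_3,y_3<2b$. Let $S$ consist of the points of $O\cap(\B\times\B)$ where $\max(x_3,y_3)\le b$ or $\min(x_3,y_3)\ge c_0$. Then $G$ is defined on $O\setminus S$. With $\dist_{\mathbb H}$ the hyperbolic distance in $\{x_3>-\eta\}$, take
\[
\phi=\dist_{\mathbb H}(x,y)-\delta\log\big((x_3+\eta)(y_3+\eta)\big),\qquad s_0=2\delta\log(1/\eta).
\]
Both partial gradients of $\phi$ are nonzero, since $\delta<1$. The value $\phi''(V,\bar V)$ does not change if the Hessian is taken in the product hyperbolic metric. Indeed, for a conformal factor $e^{2w}$ the correction in $x$ is a multiple of
\[
2\Re\big((\zeta\cdot\nabla w)(\bar\zeta\cdot\nabla_x\phi)\big)-|\zeta|^2\nabla w\cdot\nabla_x\phi=0,
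\]
and likewise in $y$. In the product metric $\dist_{\mathbb H}$ is convex. The Hessian of $-\log(x_3+\eta)$ is $(\mathrm dx_1^2+\mathrm dx_2^2)/(x_3+\eta)^2$, which is positive on nonzero null vectors. So $\phi$ is strictly pseudoconvex.

Where $\min(x_3,y_3)\ge c_0$, $\phi$ is bounded independently of $\eta$. Choose $\eta$ so that $s_0$ exceeds this bound. For $s>s_0$, the set $S\cap\{\phi\ge s\}$ then lies in $\{x_3,y_3\le b\}$ and in $\{\dist_{\mathbb H}\ge s-s_0\}$, so it is compact. Translating $x$ and $y$ by the same horizontal vector preserves $\phi$, and the translations that land in $S$ form a convex set. This gives condition (2).

We conclude that $G$ extends to $\{\phi>s_0\}$. This set contains all pairs with $|x|,|y|<\eta/2$ and $|x-y|>2\delta\eta$.

\emph{Third step.} Dilate by $1/\eta$, and apply a fixed M\"obius map that fixes $0$ and takes the upper half space onto $\B$. Write $z=x-y$. In the new coordinates there is a fixed ball $U_1$ about $0$ such that $G$ is defined for $x\ne y$ in $U_1$, provided $y\notin\B$ or $|z|>C\delta$. For $y\notin\B$ it equals $G^0$. The bounds \eqref{adm} for $A$ and $B$ are independent of $\delta$.

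Choose a new $b$ with $\B\cap\{y_3\le3b\}\Subset\frac12U_1$, and let $Y_0=\frac12U_1\cap\{y_3<3b\}$. For $t\ge1$ and $y\in Y_0$ define
\[
\rho_t(y)=r_0e^{-K|y|^2/2}\Big(\frac1t\log\big(1+e^{t(y_3-b)}\big)\Big)^{40}.
\]
Put $h=-\log\rho_t$ and $\langle h\rangle=1+\sum_{1\le|\alpha|\le4}|\partial^\alpha h|$.

The function $\varsigma(u)=\log(1+e^u)$ is log-concave. It satisfies $\varsigma\le1+u_+$, $0<\varsigma-u\varsigma'\le\log2$, and $|(\log\varsigma)^{(j)}|\le C_j(1+u_+)^{-j}$. Hence, uniformly in $t$,
\begin{equation}\label{rho}
h''\ge KI,\qquad\rho_t\langle h\rangle^{10}\le C_Kr_0,\qquad0<-\partial_t\rho_t\le Cr_0t^{-2}.
\end{equation}
Moreover $\rho_t$ has a positive lower bound for $y_3\ge2b$, decays at most exponentially in $t$ on $Y_0$, and decays at least exponentially for $y_3\le b/2$.

The constants are chosen in this order. First $K$ is large, depending on the bounds for $A$ and $B$. Then $r_0$ is small. Finally $\delta$ is so small that $C\delta$ is less than $\inf\rho_1$ and less than the lower bound just mentioned.

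The function $|z|-\rho(y)$, with $\rho=\rho_t$, is strictly pseudoconvex on its zero set. To see this, write $\omega=z/|z|$, $V=(V',V'')$ and $w=V'-V''$, and let $w_\perp$ be the part of $w$ orthogonal to $\omega$. Tangency means $\omega\cdot w=\nabla\rho\cdot V''$. The Hessian on $V$ is therefore
\[
\rho\,h''(V'',\overline{V''})+\rho^{-1}\big(|w_\perp|^2-|\omega\cdot w|^2\big).
\]
Here $V'=\omega+i\alpha$ with $\alpha$ a unit vector orthogonal to $\omega$. Both $V'$ and $V''$ are null, so $2V'\cdot w=w\cdot w$, and thus $|\omega\cdot w|\le|w_\perp|+|w|^2/2$. It follows that
\[
|w_\perp|^2-|\omega\cdot w|^2\ge-2|\omega\cdot w|^3\ge-C\rho^3|\nabla h|^3 .
\]
The Hessian is at least $\rho(K-C\rho|\nabla h|^3)$, which is positive by \eqref{rho}.

Apply Lemma \ref{sweep} on $O=\{y\in Y_0,\ \lim_t\rho_t(y)<|z|<\rho_1(y)\}$. Take $S=O\cap\{y\in\B,\ |z|\le C\delta\}$, $s_0=0$, and $\phi=1/t$ on the surface $|z|=\rho_t(y)$. Condition (1) holds by the choice of $\delta$. Condition (2) follows by moving $x$ radially away from $y$.

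The domain of $G$ over $Y_0$ is now connected and contains all the shells $\rho_t(y)\le|z|\le\rho_1(y)$. By Lemma \ref{ucp}, $G$ is almost holomorphic on it, because $G^0$ is holomorphic. From now on $G=\sum G_k\lambda^k$ is the exact solution given by Lemma \ref{series}. For $y$ near $0$ it is defined for all small $z\ne0$.

\subsection{Growth at the diagonal}
\begin{proposition}\label{growth}
For some $N$, the function $|x-y|^NG$ is square integrable near $(0,0)$ with values in $\mathscr H_{-1}$.
\end{proposition}

We first prove an estimate for the flat Laplacian. Let $D=m+\frac12$ on spherical harmonics of degree $m$ on $\mathbb S^2$. Let $\mathfrak h$ be the Hilbert space with norm $\|D^{1/2}F\|_{L^2(\mathbb S^2)}$. For $F$ of degree $m$, define $Z_jF$, of degree $m+1$, by $\partial_j(r^{-m-1}F)=r^{-m-2}Z_jF$.

If $\omega_j^\pm$ are the raising and lowering parts of multiplication by $\omega_j$, then $Z_j=-2\omega_j^+D$. Its adjoint in $\mathfrak h$ is $Z_j^*=-2\omega_j^-D$, which acts on $r^{-m-1}F$ as $z_j(2z\cdot\nabla+1)-r^2\partial_j$. The $Z_j$ commute, and
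\begin{gather*}
Z\cdot Z=0,\qquad[D,Z_j]=Z_j,\qquad\textstyle\sum_jZ_j^*Z_j=2(D+1)(D+\frac12),\\
[Z_i^*,Z_j]=2(D\delta_{ij}+M_{ij}),\qquad M_{ij}=z_j\partial_i-z_i\partial_j.
\end{gather*}
On vector fields with components of degree $m$, the map $(MV)_j=\sum_iM_{ij}V_i$ has eigenvalues $-m$, $1$, $m+1$, on the parts of spin $m+1$, $m$, $m-1$. Thus $0\le D+M\le3D$.

For $\mathfrak h$-valued functions of $y$, and with $h_j=\partial_jh$, put
\[
p_j=e^hZ_j,\qquad a_j=\partial_{y_j}-h_j(D+\tfrac12),\qquad\mathcal D_j=a_j-p_j,\qquad\mathcal P=\textstyle\sum_j\mathcal D_j^2 .
\]

\begin{lemma}\label{pestov}
If $r_0$ is small, depending on $K$, then for all $t\ge1$ and all smooth $F$ with compact support in $Y_0$,
\[
K\big(\|D^{1/2}pF\|^2+\|D^{1/2}\mathcal DF\|^2\big)\le C\|\mathcal PF\|^2 .
\]
The norms are those of $L^2(Y_0;\mathfrak h)$, and $C$ is an absolute constant.
\end{lemma}

\begin{proof}
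Since $[a_i,p_j]=0$ and $p\cdot p=0$, we have $\mathcal P=\mathsf Y-2\mathsf X$ with $\mathsf Y=a\cdot a$ and $\mathsf X=p\cdot a$. Put $\tilde a=a-2\nabla h$, $\tilde{\mathsf X}=p\cdot\tilde a$ and $q=\nabla h\cdot p$, so that $\mathsf X=\tilde{\mathsf X}+2q$. We have
\[
[\tilde a_i^*,\tilde a_j]=2h_{ij}(D+\tfrac52),\qquad[\tilde a_i^*,p_j]=-2h_ip_j .
\]
Summing over repeated indices, these relations give
\begin{align*}
\tilde{\mathsf X}^*\tilde{\mathsf X}&=p_i^*\tilde{\mathsf X}\tilde a_i^*+2h_{ij}p_i^*p_j(D+\tfrac52)-2q^*\tilde{\mathsf X},\\
p_i^*\tilde{\mathsf X}&=\tilde{\mathsf X}p_i^*+\tilde a_j[p_i^*,p_j]-2p_i^*q,\\
p_i^*q\tilde a_i^*&=\tilde{\mathsf X}^*q+h_{ij}p_i^*p_j+2q^*q .
\end{align*}
Together they yield the identity
\begin{equation}\label{exact}
\mathsf X^*\mathsf X-\tilde{\mathsf X}\tilde{\mathsf X}^*=\tilde a_j[p_i^*,p_j]\tilde a_i^*+2h_{ij}p_i^*p_j(D+\tfrac32).
\end{equation}

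As a quadratic form, the last term is at least $4K\|e^hD^{3/2}F\|^2$. The first term on the right is $2\int e^{2h}\langle(D+M)\tilde a^*F,\tilde a^*F\rangle$. Its integrand is nonnegative, so we may lower $e^{2h}$ to $e^{3h/2}$. Since $M_{ij}$ is antisymmetric in $i,j$, an integration by parts in $\int e^{3h/2}\langle M\nabla F,\nabla F\rangle$ leaves only a term containing $\nabla h$. Hence the first term is at least
\[
\tfrac12\|e^{3h/4}D^{1/2}\nabla F\|^2-C\|\langle h\rangle e^{3h/4}D^{3/2}F\|^2 .
\]

Next, expanding the squares gives
\begin{multline*}
\|\mathcal PF\|^2=\|(\mathsf Y^*-2\tilde{\mathsf X}^*)F\|^2+4\big(\|\mathsf XF\|^2-\|\tilde{\mathsf X}^*F\|^2\big)\\
+\langle[\mathsf Y^*,\mathsf Y]F,F\rangle-4\Re\langle[\mathsf X^*,\mathsf Y]F,F\rangle-8\Re\langle\mathsf Y^*F,q^*F\rangle .
\end{multline*}
In the second line, each term contains one factor $D$ or $e^hZ^{(*)}$, times an operator of order at most two in $(\nabla,D)$. After one integration by parts, that line is bounded by
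\[
C\int\langle h\rangle^5e^h\big(\|D^{1/2}\nabla F\|_{\mathfrak h}^2+\|D^{3/2}F\|_{\mathfrak h}^2\big)\,\mathrm dy .
\]
By \eqref{rho}, $\langle h\rangle^5e^{-h/2}$ is as small as we please. All the error terms are absorbed, and
\[
\|\mathcal PF\|^2\ge K\|e^hD^{3/2}F\|^2+\|e^{3h/4}D^{1/2}\nabla F\|^2 .
\]
The lemma follows, since $e^{3h/2}\ge K$ and $\langle h\rangle\le e^h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
In this proof $C$ is independent of $K,r_0,t,k$, while $C'$ is independent of $t$ and $k$. For a function $u(x,y)$, write $|u|_r=\|u(y+r\,\cdot,y)\|_{L^2(\mathbb S^2)}$. Let $\partial$ be the gradient in $(x,y)$, and put
\begin{align*}
\mathcal N_k(r,y)&=r|\nabla_x\partial G_k|_r+(1+\kappa_kr)\big(|\partial G_k|_r+\kappa_k|G_k|_r\big),\\
\mathcal M_k(r,y)&=|\Delta_xG_k|_r+|\Delta_yG_k|_r+r|\partial\Delta_xG_k|_r+r|\nabla_x\Delta_yG_k|_r .
\end{align*}
The equations $AG=BG=0$ and \eqref{shift} give
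\begin{equation}\label{MN}
\|\mathcal M(r,y)\|_{\mathscr H_s}\le C\|\mathcal N(r,y)\|_{\mathscr H_s},\qquad-1\le s\le0 .
\end{equation}

\emph{The regular part.} On the sphere $|z|=r$, split $u$ into a singular and a regular part:
\[
F[u]=(2D)^{-1}\big((D-\tfrac12)u-r\partial_ru\big),\qquad F^+[u]=u-F[u].
\]
Then $|u|_r+r|\nabla_xu|_r$ is comparable to $|DF[u]|_r+|DF^+[u]|_r$. In degree $m$ we have $\partial_r(r^{-m}2DF^+[u])=r^{1-m}\Delta_xu$.

Integrate this equation inwards from $r_1=\rho_1(y)$, with $u=\partial G_k$. This controls the terms of $\mathcal N_k$ that have no factor $\kappa_k$. For the other terms, use $|u|_r\le|u|_{r_1}+\int_r^{r_1}|\nabla_xu|_{r'}\mathrm dr'$. With $\mathcal F_k=|DF[\partial G_k]|_r$, we obtain
\begin{equation}\label{radial}
\mathcal N_k(r)\le C\Big(\mathcal F_k(r)+\mathcal N_k(r_1)+\int_r^{r_1}(\mathcal M_k+\kappa_k\mathcal N_k)\,\mathrm dr'\Big).
\end{equation}

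\emph{The singular part.} Now take $r=\rho=\rho_t(y)$. Extend $u$ smoothly into the ball $|z|<\rho$. The exterior harmonic function with boundary value $F[u]$ is then $-(4\pi|\cdot|)^{-1}*(1_{|z|<\rho}\Delta_xu)$. Differentiate it in $y$ and in $x$. The single layer potential acts on the sphere as $\rho(2D)^{-1}$, so
\begin{align*}
\mathcal D_jF[u]&=F[\partial_{y_j}u]-e_j[u],\qquad e_j[u]=\rho(2D)^{-1}\big((\omega_j+\partial_j\rho)\Delta_xu\big),\\
p_jF[u]&=F[\partial_{x_j}u]+\rho(2D)^{-1}(\omega_j\Delta_xu).
\end{align*}
In particular,
\[
\mathcal PF[G_k]=F[\Delta_yG_k]-\sum_je_j[\partial_{y_j}G_k]-\sum_j\mathcal D_je_j[G_k].
\]
By \eqref{rho}, $|\nabla\rho|+\rho|\nabla^2\rho|\le1$. With $F=F[G_k]$, these formulas give
\[
\|\mathcal PF\|_{\mathfrak h}\le C\mathcal M_k,\qquad\mathcal F_k\le C\big(\|D^{1/2}pF\|_{\mathfrak h}+\|D^{1/2}\mathcal DF\|_{\mathfrak h}+\rho\mathcal M_k\big).
\]

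Choose $\chi\in C_c^\infty(Y_0)$ equal to $1$ near $\B\cap\{y_3\le2b\}$, and let $Y=\supp\chi$. At points of $Y$ where $\chi\ne1$ there are two cases. Either $y$ lies in a compact set disjoint from $\B$, where $G=G^0$ and \eqref{green} applies, or $y_3\ge2b$, where $\rho_t$ is bounded below. In both cases $\|\mathcal N(\rho_t(y),y)\|_{\mathscr H_0}\le C'e^{C't}$. Lemma \ref{pestov}, applied to each $\chi F[G_k]$, gives
\begin{equation}\label{sing}
\|\mathcal F\|_{L^2(Y;\mathscr H_s)}\le C(K^{-1/2}+r_0)\|\mathcal M\|_{L^2(Y;\mathscr H_s)}+C'e^{C't}
\end{equation}
on the surface $r=\rho_t(y)$, for $-1\le s\le0$.

\emph{Absorption.} Let $N_0>C'$ and $t_1<\infty$. Put $u=1-1/t$ and
\[
|\!|\!|\mathcal N|\!|\!|^2=\int_1^{t_1}\!\!\int_Ye^{-2N_0t}\sum_k\beta_k^2e^{-2\kappa_ku}\mathcal N_k(\rho_t(y),y)^2\,\mathrm dy\,\frac{\mathrm dt}{t^2}<\infty .
\]
We have $\mathrm du=\mathrm dt/t^2$, and $|\partial\rho_t/\partial u|\le Cr_0$ by \eqref{rho}. By Young's inequality in $u$, the operator $\int_r^{r_1}$ has norm at most $Cr_0/\kappa_k$ on the $k$th summand. So \eqref{MN}, \eqref{radial} and \eqref{sing} give
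\[
|\!|\!|\mathcal N|\!|\!|\le C(K^{-1/2}+r_0)|\!|\!|\mathcal N|\!|\!|+C'',
\]
with $C''$ independent of $t_1$. We chose $K$ large and $r_0$ small, so $|\!|\!|\mathcal N|\!|\!|$ stays bounded as $t_1\to\infty$. For $y$ near $0$, $\rho_t(y)$ decays exponentially, so $e^{-N_0t}$ dominates a power of $\rho_t(y)$. Changing variables from $t$ to $r$ and using \eqref{rho} proves the proposition.
\end{proof}

\subsection{Recovery of $\varepsilon$, $\mu$ and $\sigma$}
Return to the Euclidean coordinates. After shrinking $W$ to a smaller ball tangent at $0$, we have $G=G^0$ for $y\in W$ near $0$.

By Proposition \ref{growth}, $G$ extends across the diagonal as a distribution with values in $\mathscr H_{-1}$. Let $\mathbf G$ be the operator with this kernel. The kernels of $\mathcal T=\mathbf GL_1$ and $\mathcal T'=L_2\mathbf G$ are supported on the diagonal. So near $0$ these are differential operators of finite order, whose coefficients are distributions in $y$ with values in $\mathscr H_{-2}$. On $W$, the difference $\mathbf G-Q_1\mathcal G$ is a differential operator $\mathcal T''$. Therefore
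\begin{equation}\label{intertwine}
L_2\mathcal T=\mathcal T'L_1,\qquad\mathcal T=Q_1+\mathcal T''L_1\quad\text{on }W.
\end{equation}

Let $\mathscr R$ be the ring of series $\sum_{k\le k_0}a_k(y)\lambda^k$ such that, for some $R$, $\|a_k\|_{C^l}\le C_lR^{|k|}$ for all $l$. By \eqref{shift}, it acts on distributions with values in $\bigcup_s\mathscr H_s$. We test \eqref{intertwine} on formal geometric optics solutions
\[
e^{\varrho\zeta\cdot y}\sum_{m\ge m_0}\varrho^{-m}a_m(y,\lambda),\qquad\zeta\cdot\zeta=0 .
\]
We let $\zeta$ range over the null vectors near a fixed one whose real plane $\operatorname{span}(\Re\zeta,\operatorname{Im}\zeta)$ is transversal to $\partial W$ at $0$.

Let $L$ be admissible, with first order part $\mathbf b\cdot\nabla$. The transport equations are
\[
(2\zeta\cdot\nabla+\mathbf b\cdot\zeta)a_{m+1}=-La_m,
\]
and $\zeta\cdot\nabla$ is a Cauchy--Riemann operator in the planes parallel to that of $\zeta$. On a small ball $V$ about $0$, a Neumann series for the Cauchy transform gives a matrix solution $\mathbf g$ of the homogeneous equation that is close to $I$. Both $\mathbf g$ and $\mathbf g^{-1}$ have entries in $\mathscr R$. This has two consequences.
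\begin{enumerate}
\item[(i)] There are formal solutions over $\mathscr R$ with leading amplitude $\mathbf g\bar\zeta$.
\item[(ii)] Let $V'$ be the union of the plane sections of $V$ that meet $W$. Suppose a formal solution on $V'$ has distribution amplitudes as above, and its leading amplitude $a$ vanishes on $W$. Then $a=0$, because the coefficients of $\mathbf g^{-1}a$ are holomorphic along the planes.
\end{enumerate}
All the sets $V'$ contain a fixed ball $V''$ about $0$.

Apply $\varrho^{-2}Q_1$ to a solution (i) for $L_1$. This gives a formal solution $u=(E,H)$ of \eqref{freq} for medium $1$, of order $\varrho^0$, with leading amplitude $(\alpha\zeta,0)$ and $\alpha$ invertible in $\mathscr R$. Exchanging $\gamma$ and $\theta$ gives one with leading amplitude $(0,\alpha'\zeta)$, where $\alpha'$ is also invertible. For these solutions set
\[
\mathbf Tu=(\mathcal TE,\,-\theta_2^{-1}\nabla\times\mathcal TE).
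\]
By \eqref{intertwine}, $L_2\mathcal TE=0$, and $\mathbf Tu=u$ on $W$. The series $P_2\mathcal TE$ is also annihilated by $L_2$ and vanishes on $W$, so it is zero by (ii). Thus $\mathbf Tu$ solves \eqref{freq} for medium $2$ on $V'$. Each of its two components then solves an admissible system, and (ii) shows that $\mathbf Tu$ contains no positive power of $\varrho$.

Suppose $\mathbf T$ has positive order. On $V''$ its principal symbol then annihilates $(\zeta,0)$ and $(0,\zeta)$. This holds for an open set of null vectors, and hence for all of them. A polynomial row vector $t(\xi)$ with $t(\zeta)\cdot\zeta=0$ on the null cone has the form $r(\xi)\xi+\xi\times t'(\xi)$. Indeed, $t\cdot\xi=r\,\xi\cdot\xi$ for a polynomial $r$, and then $(t-r\xi)\cdot\xi=0$.

So the principal part of $\mathbf T$ involves only derivatives of the divergences and curls of $E$ and $H$. By \eqref{freq}, these divergences and curls are expressions of order zero in $u$. We can therefore lower the order of $\mathbf T$ without changing its action on our solutions. Repeating this, we may assume that $\mathbf T$ is a $6\times6$ matrix.

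Write \eqref{freq} as $\nabla\times u=\mathcal C_ju$, where
\[
\mathcal C_j=\begin{pmatrix}0&-\theta_j\\\gamma_j&0\end{pmatrix}.
\]
The terms of order $\varrho$ in $\nabla\times\mathbf Tu=\mathcal C_2\mathbf Tu$ show that every null vector is an eigenvector of each $3\times3$ block of $\mathbf T$. Hence the blocks are scalars. They form a $2\times2$ matrix $\mathbf s$, and $\mathbf s=I$ on $W\cap V''$. The equation becomes
\[
\nabla\mathbf s\times u+(\mathbf s\mathcal C_1-\mathcal C_2\mathbf s)u=0 .
\]
Its leading terms give, entry by entry,
\[
\nabla\mathbf s_{ij}\times\zeta+(\mathbf s\mathcal C_1-\mathcal C_2\mathbf s)_{ij}\zeta=0 .
\]
This is linear in $\zeta$, so it holds for all $\zeta\in\mathbb C^3$. Its skew part gives $\nabla\mathbf s=0$, so $\mathbf s=I$ on $V''$. Its symmetric part then gives $\mathcal C_1=\mathcal C_2$, that is,
\[
\lambda\mu_1=\lambda\mu_2,\qquad\lambda\varepsilon_1+\sigma_1=\lambda\varepsilon_2+\sigma_2\qquad\text{in }V''.
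\]
The two media therefore agree near the chosen point of $\partial W$, which was arbitrary. This proves Theorem \ref{local}, and with it Theorem \ref{main}.\qed

\end{document}
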